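\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,lmodern,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dC}{\mathbb{C}}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\IND}{\mathbf{1}}
\newcommand{\Qe}{Q^{\mathrm{eff}}}
\newcommand{\JB}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The edge of planar Coulomb gases at every temperature]{Gumbel fluctuations at the edge of planar Coulomb gases at every temperature}
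\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the outermost particles of a planar Coulomb gas at a fixed inverse temperature $\be>0$. For $\be=2$ and a radial external field, Chafaï and Péché showed that the largest modulus has Gumbel fluctuations. We prove this for every $\be>0$. We also remove the radial symmetry: the outliers have Poisson statistics whenever the outer boundary of the droplet is regular, even if it is disconnected. The centering is explicit in terms of the free energy of the one-component plasma. These results follow from exact asymptotics of the correlation functions outside the droplet.
\end{abstract}

\maketitle

\section{Introduction}

Fix $\be>0$ and a locally Hölder continuous external field $Q:\dC\to\dR$ satisfying $\liminf_{|z|\to\infty}Q(z)/\log|z|>\be$. The Coulomb gas is the random point of $\dC^n$ whose density is a multiple of
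\begin{equation}\label{eq:gas}
\prod_{j=1}^ne^{-nQ(z_j)}\prod_{j<k}|z_j-z_k|^\be .
\end{equation}
Its empirical distribution converges to the equilibrium measure $\mu_Q$, whose compact support $S$ is called the droplet. Write $U^\mu(z):=\int\log|z-z'|\,d\mu(z')$. For a suitable constant $c_Q$, the effective potential $\Qe:=Q-\be U^{\mu_Q}-c_Q$ is nonnegative and vanishes on $S$, see \cite{ST}. Let $\Omega$ be the unbounded component of $\dC\setminus S$ and let $\Gamma:=\partial\Omega$. We assume throughout:
\begin{itemize}
\item \textbf{(A1)} $\Gamma$ is a finite union of disjoint $C^\infty$ Jordan curves. In a neighborhood of $\Gamma$, the set $S$ coincides with $\dC\setminus\Omega$, and $Q$ is $C^\infty$ with $\Delta Q>0$.
\item \textbf{(A2)} $\Qe>0$ on $\Omega$.
\end{itemize}
Near $\Gamma$, the measure $\mu_Q$ then has density $m\IND_S$ where $m:=\Delta Q/(2\pi\be)$, and $\Qe$ is $C^{1,1}$, and smooth on $\overline\Omega$, by \cite{HM} and Schauder estimates. The assumptions hold for $Q(z)=V(|z|)$ if $V(t)=t^\alpha$ with $\alpha>0$, or if $V$ is smooth with $\inf V''>0$, see \cite[Th.~IV.6.1]{ST}.

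When $\be=2$ the gas is determinantal. Rider \cite{Rider} found the Gumbel law for $\max_j|z_j|$ when $V(t)=t^2$. Chafaï and Péché \cite{CP} extended it to $V(t)=t^\alpha$, $\alpha\geq1$, and to uniformly convex $V$, and they left general $\be$ as an open problem. Still for $\be=2$ and radial fields, the hypotheses were weakened in \cite{EZ,MM}, and Ma and Meng \cite{MM} obtained sharp rates and deviations. For $\be=2$ and real analytic non radial fields, the kernel near and outside $\Gamma$ is described in \cite{HW,AC}. Matrices with i.i.d.\ entries are treated in \cite{CEX}.

For general $\be$ and quadratic $V$, the Gumbel law was conjectured by Chafaï and Ferré \cite{CF} from simulations. Ameur \cite{Ameur} and Thoma \cite{Thoma} proved that all particles lie within $\cO(\sqrt{\log n/n})$ of $S$. To our knowledge no limit law was known for any fixed $\be\neq2$.

Our formulas involve one thermodynamic constant. For a signed measure $\sigma$ set $F(\sigma):=-\frac12\iint'\log|z-z'|\,d\sigma\,d\sigma$, where the prime means that the interaction of a point charge with itself is omitted. For a disc $B$ of area $M/\rho$, let
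\[
\cK(M,\rho):=\frac1{M!}\int_{B^M}e^{-\be F(\sum_j\de_{z_j}-\rho\IND_B)}\,dz_1\cdots dz_M .
\]
By Sari and Merlini \cite{SM} (see also \cite{LN,Lewin}), the limit $f_\be:=-\lim_{M\to\infty}\frac1M\log\cK(M,1)$ exists and is finite. By scaling, uniformly in $\rho$,
\begin{equation}\label{eq:free}
\log\cK(M,\rho)=-M\big(f_\be+(1-\tfrac\be4)\log\rho\big)+o(M).
\end{equation}
Set $\ell_Q:=\int_\Gamma\sqrt m\,|dz|$ and
\[
c_n:=\log n-\Big(1+\frac\be2\Big)\log\log n+2f_\be+\Big(\frac\be2-1\Big)\log\frac{\pi\be}2+2\log\frac{\ell_Q}2 .
\]

\begin{theorem}[Radial case]\label{th:radial}
Let $\be>0$ and let $Q(z)=V(|z|)$ satisfy \textbf{(A1)} and \textbf{(A2)}. Let $t_0$ be the radius of $\Gamma$, let $\Delta_0:=V''(t_0)+\be/t_0^2$, and set
\[
a_n:=\sqrt{n\Delta_0c_n},\qquad b_n:=t_0+\sqrt{\frac{c_n}{n\Delta_0}} .
\]
Then
\[
\forall x\in\dR,\quad\lim_{n\to\infty}\dP\Big(a_n\big(\max_j|z_j|-b_n\big)\leq x\Big)=e^{-e^{-x}} .
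\]
\end{theorem}

\begin{remark}[Determinantal case]
Since $f_2=-\frac12\log(2\pi^2)$, see \cite{AJ}, for $\be=2$ we get $c_n=\log n-2\log\log n+\log(t_0^2\Delta_0/8\pi)$. This is the normalization of \cite{EZ,MM}. It agrees with the one printed in \cite{CP} when $t_0^2\Delta_0=4$, and should replace it otherwise.
\end{remark}

Radial symmetry plays no role in the proof. For $z\in\Omega$ let $z_*$ be a nearest point of $\Gamma$, and define
\[
\varrho_n(z):=e^{f_\be}\,(n\,m(z_*))^{1-\be/4}\,(2|z-z_*|)^{-\be/2}\,e^{-n\Qe(z)} .
\]

\begin{theorem}[General droplets]\label{th:poisson}
Let $\be>0$ and assume \textbf{(A1)} and \textbf{(A2)}. Let $\cA_n\subset\Omega$ be Borel sets with $\sqrt n\dist(\cA_n,S)\to\infty$ and $\int_{\cA_n}\varrho_n\to\lambda<\infty$. Then the number of particles in $\cA_n$ converges in distribution to the Poisson law of mean $\lambda$.

For an arc $I\subset\Gamma$ and $x\in\dR$, this applies to $\cA_n=\{z\in\Omega: z_*\in I,\ n\Qe(z)>c_n/2+x\}$, with $\lambda=e^{-x}\ell_Q^{-1}\int_I\sqrt m\,|dz|$. Moreover
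\[
\forall x\in\dR,\quad\lim_{n\to\infty}\dP\Big(\max_{j:\,z_j\in\Omega}n\Qe(z_j)\leq\frac{c_n}2+x\Big)=e^{-e^{-x}} .
\]
\end{theorem}

Let $G(z,x)\geq0$ be the Green function of $\Omega\cup\{\infty\}$, with singularity $-\log|z-x|$, extended by zero. Let $\om_x$ be the harmonic measure on $\Gamma$ seen from $x$. If $\Gamma$ is connected, let $\Phi$ map $\Omega$ conformally onto $\{|z|>1\}$ with $\Phi(\infty)=\infty$, and set $r_\Omega:=(|\Phi|^2-1)/|\Phi'|$.

\begin{theorem}[Exterior correlations]\label{th:corr}
Let $\be>0$, assume \textbf{(A1)} and \textbf{(A2)}, and let $\Gamma$ be connected. Fix $k\geq1$ and a sequence $d_n\to\infty$. Uniformly over $x_1,\ldots,x_k\in\Omega$ at distance at least $d_n/\sqrt n$ from $S$, the $k$-point correlation function of \eqref{eq:gas} equals
\[
(1+o(1))\prod_{i=1}^k\frac{e^{f_\be}\big(n\,e^{\om_{x_i}(\log m)}\big)^{1-\be/4}}{r_\Omega(x_i)^{\be/2}}\,e^{-n\Qe(x_i)}\ \prod_{i<j}e^{-\be G(x_i,x_j)} .
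\]
\end{theorem}

For $k=1$ and a quadratic field, such asymptotics were predicted by Can, Forrester, Téllez and Wiegmann \cite{CFTW} from a Gaussian fluctuation formula.

\subsection*{Method}
We bring $k$ charges in from infinity and compute the mean force on them with a Ward identity, in the spirit of \cite{ZW,AHM}. The continuation of the vector field across $\Gamma$ is taken from \cite{AHM}. The charges end up at about $\sqrt{\log n}$ interparticle distances from $\Gamma$, where bulk local laws such as \cite{AS} do not apply. Three estimates make the computation possible.

First, the increments of the electric potential are at most logarithmic, up to the boundary. This uses Ameur's exchange identity \cite{Ameur}, density bounds adapted from Thoma \cite{Thoma}, and Lagrange interpolation. Second, the anisotropy term, which is the known obstacle in central limit theorems \cite{LS,BBNY}, is small on average. We show this by moving the particles in an ellipse along an elliptic rotation. Third, we identify the ratio of consecutive partition functions. We combine a local surgery, which uses Newton's theorem as in \cite{LN}, with a convexity argument reminiscent of \cite{Ginibre}.

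\subsection*{Comments and open problems}
For a non radial droplet, Theorem \ref{th:poisson} also applies to sets $\{|z|>r_n\}$ and $\{\Re z>r_n\}$. It thus reduces the laws of the largest modulus and of the rightmost particle to explicit integrals. Assumption \textbf{(A2)} cannot be dropped, because zeros of $\Qe$ in $\Omega$ may carry particles \cite{ACC}. We obtain no rate of convergence. We do not treat inner edges, singular boundary points, or a temperature depending on $n$.

\section{Proof of Theorem \ref{th:corr}}\label{se:corr}

From now on we multiply all lengths by $\sqrt n$, and we keep the names $\Omega,\Gamma,G,\om_x,\Phi,r_\Omega$ for the dilated objects. We write $m(z)$ for $m(z/\sqrt n)$, and $\zeta(z):=\frac n\be\Qe(z/\sqrt n)$. Let $\nu$ be the dilated equilibrium measure, of mass $n$. Fix a small $\de>0$ and a constant $A$. To cover disconnected droplets later, we treat two models at once.
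\begin{itemize}
\item In the \emph{global model}, $O:=\dC$ and $u:=0$.
\item In a \emph{local model}, $\Gamma$ denotes a single component of the outer boundary and $\Omega$ its exterior. We set $O:=\{\dist(\cdot,\dC\setminus\Omega)<4\de\sqrt n\}$, restrict $\nu$ to $O$, and let $u$ be any harmonic function on $O$ with $|\nabla u|\leq A\log n/\sqrt n$.
\end{itemize}
In both models there are $N$ particles in $O$, where $|N-\nu(\dC)|\leq A\log n$. Such pairs $(u,N)$ are called admissible. We write
\[
D:=\dC\setminus\Omega,\quad s:=\dist(\cdot,D),\quad\cC_j:=\{\dist(\cdot,\Gamma)<j\de\sqrt n\},\quad\JB z:=2+|z|,
\]
as well as $G(z):=G(z,\infty)$, $\om:=\om_\infty$ and $\gamma:=\log\operatorname{cap}D$. On $\cC_4$ we have $\nu=m\IND_D$ and $\Delta\zeta=2\pi m\IND_\Omega$. The assumptions and the usual bound on the Poisson kernel give
\begin{equation}\label{eq:geo}
\zeta\geq cn\log\Big(1+\frac{s^2}n\Big)\ \text{on }O,\quad G\leq C\log\Big(1+\frac s{\sqrt n}\Big),\quad\om_x\{|\cdot-x|>r\}\leq\frac{Cs(x)}r .
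\end{equation}
In particular $|u(x)-\om_x(u)|\leq C(1+s(x))\log^2n/\sqrt n$ on $O\cap\Omega$.

We need two perturbations of the gas. The first is a smooth function $b$ supported in $D\cap\cC_1$, with $|b|\leq m/2$ and $\int|b|\leq A\log n$, which is added to the background. With $X:=\sum_{j\leq N}\de_{z_j}$, set $m_b:=m+b$ and
\begin{gather*}
H_b(X):=F(X-\nu-b)+X(\zeta)-(X-\nu-b)(u),\qquad K_N(b):=\frac1{N!}\int_{O^N}e^{-\be H_b},\\
q:=N-(\nu+b)(\dC),\qquad h^\circ:=U^{X-\nu-b},\qquad K_N:=K_N(0).
\end{gather*}
The gas \eqref{eq:gas} is the global model with $N=n$ and density proportional to $e^{-\be H_0}$. The second perturbation consists of $k\geq0$ fixed charges $x_i\in\Omega$ with $s(x_i)\geq d$, where $4\leq d\leq\de\sqrt n$. If $k=0$ we take $d=\de\sqrt n$. The \emph{perturbed gas} has density proportional to $e^{-\be H_b+\be\sum_ih^\circ(x_i)}$, and its potential is
\[
h:=h^\circ+u+\sum_i\log|\cdot-x_i| .
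\]
Let $\rho=\rho_1,\rho_2,\ldots$ be the correlation functions of $X$, and let $\bar h(y)$ be the mean of $h$ over the disc $B(y,1)$. Constants depend only on $Q,\be,\de,A,k$, the integer $n$ is large, and $\|\cdot\|_p$ is the norm of $L^p(\dP)$.

\begin{lemma}[A priori bounds]\label{le:apriori}
For the perturbed gas:
\begin{enumerate}
\item[(i)] if $y\in\cC_3$ then $\dE e^{cX(B(y,1))}\leq C$, $\rho(y)\leq C$, and $\rho_2(z,y)\leq C\rho(z)$ for all $z$;
\item[(ii)] $\rho\leq Ce^{-\be\zeta/2}$ on $O\cap\Omega$;
\item[(iii)] if $y\in D\cap\cC_2$, $x\in\cC_2$ and $\min_i|x-x_i|\geq1$, then $\|h(x)-\bar h(y)\|_p\leq C_p\log\JB{x-y}$ for all $1\leq p<\infty$.
\end{enumerate}
\end{lemma}

In the rest of this section $\Gamma$ is connected and the gas is unperturbed. Define
\[
\Theta:=(1-\tfrac\be4)\log m-\be u,\qquad\Lambda(z,x):=\log|z-x|+G(z,x)-G(z)-G(x).
\]
The function $\Lambda$ is smooth and symmetric on $\Omega^2$. It tends to $\gamma$ as $z,x\to\infty$, and $\Lambda(x,x)=\log r_\Omega(x)-2G(x)$.

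\begin{lemma}[Characteristic polynomial]\label{le:moments}
If $C\leq d\leq\de\sqrt n$ and $s(x_i)\geq d$ for all $i\leq k$, then
\begin{multline*}
\log\dE\,e^{\be\sum_ih^\circ(x_i)}=\sum_i\big[\be q(G(x_i)+\gamma)+\om_{x_i}(\Theta)-\om(\Theta)\big]\\
-\frac\be2\sum_{i,j}\big(\Lambda(x_i,x_j)-\gamma\big)+\cO(d^{-1/16}).
\end{multline*}
\end{lemma}

\begin{lemma}[Sublinear increments]\label{le:incr}
Let
\[
\Psi(N):=\log K_N-\frac\be2(N-\nu(\dC))^2\gamma+N\big(f_\be+\om(\Theta)\big).
\]
There are numbers $\varepsilon_p$, tending to $0$ as $|p|\to\infty$, with the following property. For each integer $p$ with $|p|\geq C$, all $n\geq n_0(p)$ and all admissible $(u,N)$,
\[
\Psi(N)\leq\Psi(N+p)+\varepsilon_p|p| .
\]
\end{lemma}

These lemmas are proved in Sections \ref{se:apriori} to \ref{se:incr}. Shifting $N$ by a fixed integer preserves admissibility for large $n$, with $A+1$ in place of $A$.

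\begin{proof}[Proof of Theorem \ref{th:corr}]
By definition,
\[
\rho_k(x_1,\ldots,x_k)=\frac{K_{N-k}}{K_N}\prod_ie^{\be(u-\zeta)(x_i)}\prod_{i<j}|x_i-x_j|^\be\ \dE_{N-k}\,e^{\be\sum_ih^\circ(x_i)} .
\]
Apply Lemma \ref{le:moments}, with net charge $q-k$ where $q=N-\nu(\dC)$. Collecting terms gives
\begin{equation}\label{eq:rhok}
\rho_k(x_1,\ldots,x_k)=e^{\Psi(N-k)-\Psi(N)+\cO(d^{-1/16})}\prod_i\tilde\rho(x_i)\prod_{i<j}e^{-\be G(x_i,x_j)},
\end{equation}
where
\[
\tilde\rho(x):=r_\Omega(x)^{-\be/2}\exp\big(f_\be-\be\zeta(x)+\be u(x)+\om_x(\Theta)+\be qG(x)\big).
\]
We claim that for each fixed integer $p$, uniformly over admissible pairs,
\begin{equation}\label{eq:ratio}
\Psi(N+p)-\Psi(N)\longrightarrow0 .
\end{equation}
Take any admissible sequence. Two applications of Lemma \ref{le:incr} bound $\Psi(N+p)-\Psi(N)$ from above, and likewise from below. Along a subsequence it therefore has a limit $\Psi_\infty(p)$ for every $p$. By the same lemma, $\Psi_\infty(p)\leq o(|p|)$ as $|p|\to\infty$.

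Fix a large $d$ and let $Y:=X(\{d\leq s\leq d+1\})$ in the gas with $N+p$ particles. The integral of $\tilde\rho$ over this strip is at least $c(d)\sqrt n$, so $\dE Y\to\infty$. Insert \eqref{eq:rhok} with $k=1,2$ into $\dE\,Y(Y-1)\geq(\dE Y)^2-\dE Y$, and use $G\geq0$. We get
\[
\Psi_\infty(p-2)-2\Psi_\infty(p-1)+\Psi_\infty(p)\geq-Cd^{-1/16}.
\]
Since $d$ is arbitrary, $\Psi_\infty$ is convex. A convex function on $\mathbb Z$ which is at most $o(|p|)$ in both directions is constant, and \eqref{eq:ratio} follows.

The theorem is \eqref{eq:rhok} and \eqref{eq:ratio} for the global model with $N=n$, in the original units.
\end{proof}

\section{Proof of Theorems \ref{th:poisson} and \ref{th:radial}}

\begin{proof}[Proof of Theorem \ref{th:poisson}]
After dilation, $\varrho_n$ becomes $\varrho=e^{f_\be}m(z_*)^{1-\be/4}(2s)^{-\be/2}e^{-\be\zeta}$. By \eqref{eq:geo} and Lemma \ref{le:apriori}(ii), the integrals of $\rho$ and $\varrho$ over $\{s>\log n\}$ tend to $0$. We may thus assume $\cA_n\subset\{d_n\leq s\leq\log n\}$ with $d_n\to\infty$.

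Consider first a local model. On $\cA_n$, the bounds \eqref{eq:geo} give $\tilde\rho=(1+o(1))\varrho$. The formula
\[
G(x,x')=\frac12\log\Big(1+\frac{(|\Phi(x)|^2-1)(|\Phi(x')|^2-1)}{|\Phi(x)-\Phi(x')|^2}\Big)
\]
gives $G(x,x')\leq Cs(x)s(x')/|x-x'|^2$. Hence, for $0<\varepsilon<1$, we have $G(x,x')\leq C\varepsilon$ unless $|x-x'|\leq s(x')/\varepsilon$. For any given $x$, these exceptional $x'\in\cA_n$ have $\varrho$-mass at most $C\varepsilon^{-1}\int_{d_n}^\infty te^{-ct^2}dt\to0$. By \eqref{eq:rhok} and \eqref{eq:ratio}, the $k$-th factorial moment of $X(\cA_n)$ tends to $\lambda^k$. This proves the Poisson limit in local models, uniformly over admissible pairs.

Now take the gas \eqref{eq:gas}, one component of the outer boundary, and the associated set $O$. Given the particles outside $O$, those inside form a local model with $u=U^{(X-\nu)|_{O^c}}$, provided that $(u,N)$ is admissible. To check this, let $\chi$ be a cutoff at scale $\sqrt n$, equal to $1$ within distance $\de\sqrt n$ of $O$ and to $0$ beyond distance $2\de\sqrt n$. Let $h$ be the potential of the whole gas and let $y\in\Gamma$. If no particle has $s>\log n$, then for $z\in O$,
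\begin{align*}
N-\nu(O)&=\frac1{2\pi}\int(h-\bar h(y))\,\Delta\chi,\\
2\partial u(z)&=\frac1{2\pi}\int(h(z')-\bar h(y))\,\Delta_{z'}\frac{1-\chi(z')}{z-z'}\,dz' .
\end{align*}
The two Laplacians are $\cO(n^{-1})$ and $\cO(n^{-3/2})$, and they vanish off the support of $\nabla\chi$. Apply Lemma \ref{le:apriori}(iii) to the global model, with $4\de$ in place of $\de$. It shows that $(u,N)$ is admissible with probability at least $1-C/A-o(1)$, where $C$ does not depend on $A$.

Pass to a subsequence along which $\int_{\cA_n\cap O}\varrho$ converges for each component. Since $A$ is arbitrary, the conditional law of $X(\cA_n\cap O)$ given the particles outside $O$ converges in probability to a deterministic Poisson law. The counts of the different components are therefore asymptotically independent, and the first assertion follows.

We compute $\lambda$ in the original units. At distance $s\leq\log n/\sqrt n$ from $\Gamma$, we have $n\Qe=\pi\be\,m(z_*)\,ns^2+o(1)$. The substitution $t=\pi\be\,m(z_*)\,ns^2$ gives
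\[
\int_{\cA_n}\varrho_n\sim\sqrt n\,e^{f_\be}\,2^{-1-\be/2}(\pi\be)^{(\be-2)/4}\int_I\sqrt m\,|dz|\int_{c_n/2+x}^\infty t^{-(\be+2)/4}e^{-t}\,dt .
\]
By the definition of $c_n$, this tends to $e^{-x}\ell_Q^{-1}\int_I\sqrt m\,|dz|$. Replacing $I$ by $\Gamma$ yields the Gumbel law.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:radial}]
Since $\nabla\Qe=0$ on $\Gamma$, we have $t_0V'(t_0)=\be$, so $\Delta Q=\Delta_0$ on $\Gamma$. Hence $n\Qe(b_n+x/a_n)=c_n/2+x+o(1)$. The last computation then shows that Theorem \ref{th:poisson} applies to $\cA_n=\{|z|>b_n+x/a_n\}$ with $\lambda=e^{-x}$.
\end{proof}

\section{Proof of Lemma \ref{le:apriori}}\label{se:apriori}

Let $h_j:=h-\log|\cdot-z_j|$, define $h_j^\circ$ likewise, and set $v_j:=h_j-\zeta$. Given the other particles, $z_j$ has density proportional to $e^{\be v_j}$ on $O$. Fubini's theorem gives the exchange identity of \cite{Ameur}: for $f\geq0$,
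\begin{equation}\label{eq:exch}
\dE\sum_j\int_Of(z_j,x)\,e^{\be(v_j(x)-v_j(z_j))}\,dx=\dE\sum_j\int_Of(x,z_j)\,dx .
\end{equation}

\begin{proof}[Proof of (i)]
Let $B:=B(y,1)$, with $B(y,6)\subset\cC_4$, and let $z_j\in B$. On $\cC_4$ we have $\Delta v_j\geq2\pi\sum_{i\neq j}\de_{z_i}-C$. So the mean of $v_j$ over $B(z_j,4)$ is at least $v_j(z_j)+cX(B)-C$. Jensen's inequality and \eqref{eq:exch} give
\[
\dE\big[X(B)e^{cX(B)}\big]\leq C\,\dE X(B(y,5))\leq C\sup_{|y'-y|\leq5}\dE X(B(y',1)).
\]
By Jensen's inequality again, if $\dE X(B(y,1))$ exceeds a large constant, then it is at least twice as large at some $y'$ with $|y'-y|\leq5$. Starting from $y\in\cC_{7/2}$, it would exceed $N$ after $\cO(\log n)$ steps. It is therefore bounded on $\cC_{7/2}$, and the display gives the exponential moment.

The function $e^{\be v_j+C|\cdot-y|^2}$ is subharmonic on $B$, so $\rho(y)\leq C\int_B\rho\leq C$. This argument allows fixed charges at arbitrary positions. Adding one at $z$ gives $\rho_2(z,y)\leq C\rho(z)$.
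\end{proof}

\begin{proof}[Proof of (ii)]
Up to an additive constant, $\log\rho+\be(\zeta-u)$ equals
\[
\log\dE_{N-1}e^{\be h^\circ}+\be\sum_i\log|\cdot-x_i| .
\]
This function is subharmonic on $\Omega$, and it is $\be(q+k-1)\log|z|+\cO(1)$ at infinity. By (i) and the maximum principle,
\[
\log\rho(z)+\be\zeta(z)\leq C+\be\big(u(z)-\om_z(u)\big)+\be(q+k-1)G(z).
\]
By \eqref{eq:geo}, the right side is at most $C+\be\zeta(z)/2$.
\end{proof}

\begin{proof}[Proof of (iii)]
We shall use the inequality $(\log n)\min(1,r/\sqrt n)\leq C\log(2+r)$. Together with $|y-x_i|\geq4$, it gives
\[
(h-h^\circ)(z)-(h-h^\circ)(y)\leq C\log\JB{z-y}\qquad(z\in O).
\]
The same bound holds in absolute value if $\min_i|z-x_i|\geq1$. So it suffices to treat $h^\circ$.

\emph{Step 1: a lower bound at the particles.} The mean of $v_j$ over $B(y,1)$ is at least $\bar h(y)-\log\JB{z_j-y}-C$. Apply Jensen's inequality and \eqref{eq:exch} with $f(z,x)=\JB{z-y}^{-3}\IND_{B(y,1)}(x)$. This shows that
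\[
\Xi:=\sum_j\JB{z_j-y}^{-3-\be}e^{\be(\bar h(y)-v_j(z_j))}
\]
satisfies $\dE\,\Xi\leq C$. For every $j$ we have
\begin{equation}\label{eq:atpart}
e^{\bar h^\circ(y)-h_j^\circ(z_j)+\zeta(z_j)}\leq\Xi^{1/\be}\JB{z_j-y}^C .
\end{equation}

\emph{Step 2: interpolation.} Let $x\in\cC_{5/2}$, and let $M$ be a large integer to be chosen. Take two uniform measures on discs in $D\cap\cC_3$, both with density at most $m/4$. The first, $\mu_1$, has mass $M$ and lies within $C\sqrt M$ of $y$. The second, $\mu_2$, has mass $|q|$ and radius $\de\sqrt n/2$. Then, for all $z$,
\begin{equation}\label{eq:barrier}
U^{\mu_1+\mu_2}(x)-U^{\mu_1+\mu_2}(z)\leq C_M\log\JB{x-y}-(M-C)\log\JB{z-y},
\end{equation}
where only $C_M$ depends on $M$. The function $W:=U^{\nu+b-\mu_1-\mu_2}$ is the potential of a positive measure of mass at most $N-M$.

We use the Ohsawa--Takegoshi theorem \cite{OT} in dimension one: if $W$ is subharmonic on $\dC$ and finite at $x$, there is an entire function $R$ with
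\[
R(x)=e^{W(x)},\qquad\int|R(z)|^2e^{-2W(z)}(1+|z-x|^2)^{-2}\,dz\leq C_0,
\]
where $C_0$ is absolute. For our $W$, this forces $R$ to be a polynomial of degree less than $N$. We claim that
\begin{equation}\label{eq:R}
|R(z)|\leq C\JB{x-y}^2\JB{z-y}^Ce^{W(z)+\zeta(z)}\qquad(z\in O).
\end{equation}
If $z\in\Omega\cup\cC_3$ then $\Delta W\leq C$ on $B(z,1)$, and we apply the submean inequality to $|R|^2e^{-2W+C|\cdot-z|^2}$. Otherwise $|z-y|\geq\de\sqrt n$. Since $Q$ is Hölder, $W\leq W+\zeta\leq W(z)+\zeta(z)+1$ on a disc $B(z,n^{-C})$, and we apply the submean inequality to $|R|^2$ there. This proves \eqref{eq:R}.

With $P(z):=\prod_j(z-z_j)$, Lagrange's formula reads
\[
\frac{R(x)}{P(x)}=\sum_j\frac{R(z_j)}{P'(z_j)(x-z_j)} .
\]
Here $\log|P|=h^\circ+U^{\nu+b}$ and $\log|P'(z_j)|=(h_j^\circ+U^{\nu+b})(z_j)$. Insert \eqref{eq:atpart}, \eqref{eq:barrier} and \eqref{eq:R}, and fix $M$ large enough. We obtain
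\[
e^{\bar h^\circ(y)-h^\circ(x)}\leq C\JB{x-y}^C\,\Xi^{1/\be}\sum_j\frac{\JB{z_j-y}^{-3}}{|x-z_j|} .
\]
The last sum has bounded expectation. Indeed (i) handles the particles in $\cC_3$, and each of the others contributes $\cO(n^{-2})$. Taking logarithms gives
\[
\|(\bar h^\circ(y)-h^\circ(x))_+\|_p\leq C_p\log\JB{x-y}.
\]

\emph{Step 3: the upper bound.} If $x\in D\cap\cC_2$, then $h^\circ(x)\leq\bar h^\circ(x)+C$ because $\Delta h^\circ\geq-C$ near $x$. Step 2 with base point $x$, averaged over $B(y,1)$, bounds $(\bar h^\circ(x)-\bar h^\circ(y))_+$. If $x\in\Omega\cap\cC_2$, subharmonicity gives $h^\circ(x)\leq\om_x(h^\circ)+qG(x)$. We conclude by the bound just proved on $\Gamma$, Minkowski's inequality and \eqref{eq:geo}.
\end{proof}

\section{Proof of Lemma \ref{le:moments}}\label{se:moments}

We identify vector fields with complex functions. We fix a smooth radial cutoff $0\leq\varphi\leq1$, equal to $1$ on $B(0,1/2)$ and supported in $B(0,1)$. The next lemma is proved in Section \ref{se:ward}.

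\begin{lemma}[Ward identity]\label{le:ward}
For the perturbed gas there are functions $\theta$ and $\vartheta$ on $\cC_{3/2}\cap\{s<d/2\}$, bounded in modulus by $C(1+s)^{-3/2}$, with the following properties.
\begin{enumerate}
\item[(i)] For every Lipschitz field $\psi$ with compact support in $\cC_1\cap\{s<d/2\}$,
\[
\dE\Big[\int_Dm_b\,\psi\cdot\nabla h-X(\psi\cdot\nabla\zeta)\Big]=-\Big(\frac1\be-\frac14\Big)\int_Dm_b\dv\psi+\mathrm{Err}(\psi),
\]
where $\mathrm{Err}(\psi):=\Re\int\theta\,\bar\partial\psi+\int\vartheta\dv\psi$.
\item[(ii)] Let $y\in\cC_1$ and $1\leq\ell\leq\de\sqrt n/10$, with $|\nabla m_b|\leq C/\ell$ on $D\cap B(y,2\ell)$. If $f:D\to\dC$ is supported in $B(y,\ell)$, bounded by $1$ and $\ell^{-1}$-Lipschitz, then
\[
\Big|\int_Df\theta\Big|+\Big|\int_Df\vartheta\Big|\leq C\ell^{2-1/16}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:moments}]
Put $a_i:=1/\overline{\Phi(x_i)}$. For $0<r\leq\max_i|a_i|$, define $x_i(r)$ by $1/\overline{\Phi(x_i(r))}=\min(1,r/|a_i|)\,a_i$. The charges thus come from infinity, and each one stops at its destination. At time $r$ they are all at distance at least $d_r:=c\sqrt n(1-r)$ from $D$, and at the final time $d_r\geq c'd$. As $r\to0$, the difference between the left side in the lemma and the main terms on the right tends to $0$, by dominated convergence at fixed $n$.

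The derivative in $r$ of the left side is the sum, over the moving charges $x=x_j(r)$, of $\be\,\dE(X-\nu)(\partial_r\log|\cdot-x|)$. Here $\dE$ refers to the gas perturbed by the charges $x_i(r)$, and $\partial_r$ acts only through $x$. We shall prove
\begin{multline}\label{eq:force}
\be\,\dE(X-\nu)(\partial_r\log|\cdot-x|)\\
=\be q\,\partial_rG(x)+\partial_r\om_x(\Theta)-\be\sum_i\partial_r\Lambda(z,x)\big|_{z=x_i(r)}+\cO\big(\sqrt n\,d_r^{-17/16}\big).
\end{multline}
Since $\Lambda$ is symmetric, summing over the moving charges and integrating in $r$ then gives the lemma.

\emph{The vector field.} Write $a:=1/\overline{\Phi(x)}=re^{i\alpha}$ and $g:=\partial_rG(\cdot,x)$. On $\Omega$ we have $G(\cdot,x)=\log|(\Phi-a)/(1-\bar a\Phi)|$, so
\[
g=\Re\mathcal G,\qquad\mathcal G:=-\frac{e^{i\alpha}}{\Phi-a}+\frac{e^{-i\alpha}\Phi}{1-\bar a\Phi}.
\]
Extend $\Phi$ across $\Gamma$ as the dilation of a fixed smooth diffeomorphism. Let
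\[
\ell(z):=d_r+|z-\Phi^{-1}(e^{i\alpha})|,\qquad\mathcal R:=\big\{\big||\Phi|-1\big|\leq c_1|\Phi-a|\big\},
\]
with $c_1$ small. On $\mathcal R$, both $|\Phi-a|$ and $|1-\bar a\Phi|$ are comparable to $\ell/\sqrt n$. Hence $|\nabla^j\mathcal G|\leq C\sqrt n\,\ell^{-1-j}$ there, for $j\leq3$. Define
\begin{align*}
\psi&:=\frac Jm,\quad J:=\frac1{2\pi}(\partial_2,-\partial_1)\Big[\varphi\Big(\frac{1-|\Phi|}{c_1|\Phi-a|}\Big)\Im\mathcal G\Big]&&\text{on }D,\\
\psi&:=\varphi\Big(\frac s{c_2d_r}\Big)\frac g{\partial_s\zeta}\,\nabla s&&\text{on }\Omega,
\end{align*}
where $c_2<1/2$ is so small that $\psi$ is supported in $\mathcal R$. Then $\dv J=0$. On $\Gamma$, the Cauchy--Riemann equations give $J=\nabla g/2\pi$, with $\nabla g$ taken from outside. Also $g=\partial_s\zeta=0$ and $\partial_s^2\zeta=2\pi m$ there. It follows that $\psi$ is continuous across $\Gamma$, and Lipschitz.

\emph{The errors.} On $D$ we have $|\nabla^j\psi|\leq C\sqrt n\,\ell^{-2-j}$ for $j\leq2$. Take a partition of unity by discs of radius $c\ell$, with boundedly many discs for each dyadic value of $\ell\geq d_r$. By Lemma \ref{le:ward}(ii), $D$ contributes $\cO(\sqrt n\,d_r^{-17/16})$ to $\mathrm{Err}(\psi)$.

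On $\Omega$, dividing both $g$ and $\partial_s\zeta$ by $s$ shows that $|\nabla\psi|\leq C\sqrt n\,\ell^{-2}/d_r$. Since $(1+s)^{-3/2}$ is integrable in $s$, the contribution of $\Omega$ is $\cO(\sqrt n\,d_r^{-2})$.

Finally, $g-\psi\cdot\nabla\zeta$ is bounded by $|g|$ and vanishes where $s\leq c_2d_r/2$. On $\Omega\cap\mathcal R$ we have $|g|\leq C\sqrt n\,s\ell^{-2}$. On $\Omega\setminus\mathcal R$ we have $s\geq c\ell$ and $|g|\leq C\sqrt n\,|\Phi|^2(1+|\cdot-x|^{-1})$. So Lemma \ref{le:apriori}(ii) gives $\dE X(|g-\psi\cdot\nabla\zeta|)\leq C\sqrt n\,e^{-cd_r^2}$.

\emph{The main terms.} The flux of $J$ through $\Gamma$ is the signed measure $\partial_r\om_x$. Therefore
\[
\int_Dm\dv\psi=-\int_DJ\cdot\nabla\log m=-\partial_r\om_x(\log m),\qquad\int_Dm\,\psi\cdot\nabla h=(\partial_r\om_x)(h).
\]
The balayage formula $U^{\om_x}(z)=\log|z-x|+G(z,x)-G(x)$ gives
\begin{multline*}
(\partial_r\om_x)(h)=(X-\nu)(\partial_r\log|\cdot-x|)+X(g)-q\,\partial_rG(x)\\
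+\sum_i\partial_r\Lambda(z,x)\big|_{z=x_i(r)}+\partial_r\om_x(u).
\end{multline*}
In Lemma \ref{le:ward}(i), the term $X(g)$ cancels $X(\psi\cdot\nabla\zeta)$ up to the error above. This proves \eqref{eq:force}.
\end{proof}

\section{Proof of Lemma \ref{le:ward}}\label{se:ward}

\begin{proof}[Proof of the pointwise bounds and of (i)]
Let $\eta$ be a smooth radial probability density supported in $B(0,1)$. The function $\kappa(z):=z^{-2}+\partial(\eta*z^{-1})$ vanishes outside $B(0,1)$. Define
\[
T:=(2\partial h)^2-\sum_j\kappa(\cdot-z_j),\qquad\theta:=\frac{\dE T}{2\pi},\qquad\vartheta:=\frac{\eta*\rho}4-\frac\rho\be+\Big(\frac1\be-\frac14\Big)m_b\IND_D .
\]
The double poles cancel, so $T$ is locally integrable on $\cC_{3/2}\cap\{s<d/2\}$. The bound on $\vartheta$ follows from Lemma \ref{le:apriori}(i) and (ii).

To bound $\theta(z)$, let $r:=\max(1,s(z)/2)$ and let $y\in D$ be nearest to $z$. Green's formula gives
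\[
2\partial h(z)=\sum_jS_j+Y,\qquad S_j:=\frac{\varphi((z-z_j)/r)}{z-z_j}.
\]
Here $Y$ is the integral of $h-\bar h(y)$ against a function which is $\cO(r^{-3})$ and supported in $B(z,r)$, plus a bounded background term which vanishes if $r>1$. By Lemma \ref{le:apriori}(iii), $\|Y\|_3\leq C\log\JB r/r$. Now
\[
T(z)=\sum_{i\neq j}S_iS_j+\sum_j\big(S_j^2-\kappa(z-z_j)\big)+2Y\sum_jS_j+Y^2 ,
\]
and the terms of the second sum are bounded. On $B(z,r)$, both $\rho$ and $\rho_2$ are at most $Ce^{-cr^2}$. Also $(\sum|S_j|)^{3/2}\leq\sum|S_j|^{3/2}+\sum_{i\neq j}|S_i||S_j|^{1/2}$. Hölder's inequality therefore yields
\begin{equation}\label{eq:grad}
\|\partial h(z)\|_{3/2}\leq C,\qquad\dE|T(z)|\leq C(1+s(z))^{-3/2}.
\end{equation}

Near $z_j$ we have $(2\partial h)^2=(z-z_j)^{-2}+4\partial h_j/(z-z_j)+(2\partial h_j)^2$. Hence, as distributions,
\[
\bar\partial T=4\pi\sum_j\partial h_j(z_j)\,\de_{z_j}-4\pi m_b\IND_D\,\partial h-\pi\,\partial(\eta*X).
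\]
Testing against $\psi$ and taking real parts gives
\[
\sum_j(\psi\cdot\nabla h_j)(z_j)=\int_Dm_b\,\psi\cdot\nabla h-\frac1{2\pi}\Re\int T\,\bar\partial\psi-\frac14X(\eta*\dv\psi).
\]
Integration by parts in $z_j$ gives $\dE\sum_j[\dv\psi+\be\,\psi\cdot\nabla(h_j-\zeta)](z_j)=0$. Together these two identities give (i).
\end{proof}

For (ii), and again in Section \ref{se:incr}, we cut a piece out of the gas. Let $L$ be large, let $w:=L^{1/3}$, and choose the origin so that $B(0,4L)\subset D\cap\cC_{3/2}$. Let $|\cdot|_*$ be a Euclidean norm with $|z|\leq|z|_*\leq2|z|$. Let $0\leq\chi\leq1$ be a smooth function of $|z|_*$, equal to $1$ for $|z|_*\leq L-w$ and to $0$ for $|z|_*\geq L$, with $|\nabla^j\chi|\leq C_jw^{-j}$. The region in between is called the \emph{layer}. Its area is $\cO(Lw)$. Set
\[
\tilde h:=\varphi(\cdot/4L)\,(h-\bar h(0)),\qquad\sigma:=\Delta\tilde h/2\pi .
\]
Then $U^\sigma=\tilde h$, and $\sigma=X-m_b$ on $B(0,2L)$. By \eqref{eq:grad} and Lemma \ref{le:apriori}, $\dE|\sigma|(\dC)\leq CL^2$. For smooth $f$ and $K$, the same lemma gives
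\begin{equation}\label{eq:test}
\|\sigma(f)\|_3\leq C\log L\int|\Delta f|,\qquad\dE\Big|\iint K\,d\sigma\,d\sigma\Big|\leq C\log^2L\iint|\Delta_z\Delta_{z'}K|,
\end{equation}
where all variables on the right range over $B(0,4L)$.

\begin{lemma}[Cost of a cut]\label{le:cut}
If $R$ is a linear isometry of $|\cdot|_*$, then
\[
\dE\Big|\iint'\log|Rz-z'|\,\chi(z)(1-\chi(z'))\,d\sigma\,d\sigma\Big|\leq CL^{4/3}\log^3L .
\]
If $k$ is homogeneous of degree $0$, with bounded $C^4$ norm on the unit circle, then
\[
\dE\Big|\iint'k(z-z')\,\chi(z)\chi(z')\,d\sigma\,d\sigma\Big|\leq CL^2\log^2L .
\]
\end{lemma}

\begin{proof}
Write $\log|\cdot|=\varphi\log|\cdot|+k_1$. The first part involves only points within distance $\cO(1)$ of the layer, and contributes $\cO(Lw)$ by Lemma \ref{le:apriori}(i). For $k_1$, restoring the self-interactions costs $\cO(Lw\log L)$, and then we use \eqref{eq:test}. The resulting terms are bounded by
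\[
|\nabla^i\chi(z)|\,|\nabla^j(1-\chi)(z')|\,|\nabla^{4-i-j}k_1(Rz-z')|,\qquad0\leq i,j\leq2 .
\]
Their integrals are $\cO(Lw)$ if $i+j=0$, and $\cO(Lw\log L)$ if $i+j\in\{1,2\}$. They are $\cO(w^{-3}\cdot Lw\cdot L)$ if $i+j=3$, and $\cO(w^{-4}(Lw)^2\log L)$ if $i+j=4$. All of these are $\cO(L^{4/3}\log L)$.

The second bound is proved in the same way. The short range part and the term $i=j=0$ are now $\cO(L^2)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:ward}(ii)]
We may assume that $\ell$ is large and $f$ is real. Let $L:=\ell^{1/4}$ and $\alpha\in\{1/2,i/2\}$. The real linear map $z\mapsto iz+\alpha\bar z$ has trace $0$ and determinant $3/4$. Its flow $R_t$ preserves area and a norm $|\cdot|_*$ as above. We claim that, for any choice of origin with $B(0,4L)\subset D\cap B(y,2\ell)$,
\begin{equation}\label{eq:shear}
\Big|\Re\Big(\alpha\int\chi^2\theta\Big)\Big|+\Big|\int\chi^2\vartheta\Big|\leq CL^{7/4}.
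\end{equation}
This suffices. Indeed, restrict $f$ to the points of $D$ at distance more than $4L$ from $\Gamma$, and convolve with $\chi^2/\int\chi^2$. This changes $f\IND_D$ by $\cO(L\ell)$ in $L^1$. Since $\theta$ and $\vartheta$ are bounded, $\Re(\alpha\int_Df\theta)$ and $\int_Df\vartheta$ are $\cO(L\ell+\ell^2L^{-1/4})$, for both values of $\alpha$.

The bound for $\vartheta$ in \eqref{eq:shear} follows from \eqref{eq:test}, applied to $\chi^2$ and $\eta*\chi^2$, and from $\int|\chi^2-\eta*\chi^2|\leq CL$. For $\theta$ we introduce
\[
I:=\iint'\frac{\bar z-\bar z'}{z-z'}\,\chi(z)\chi(z')\,d\sigma\,d\sigma .
\]

\emph{Step 1: $\Re(\alpha\,\dE I)$ is small.} Move each particle $z_j$ to $R_tz_j$, independently, with probability $\chi(z_j)$. Call the new configuration $X'$. Since $h-U^\sigma$ is constant on $B(0,2L)$, the total energy of the perturbed gas changes by $\mathcal D:=F(\sigma+X'-X)-F(\sigma)$. The move preserves Lebesgue measure, because $\chi\circ R_t=\chi$ and $\det R_t=1$. Hence $\dE e^{-\be\mathcal D}=1$, and $\dE\mathcal D\geq0$ by Jensen's inequality.

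Given $X$, the mean of $\sigma+X'-X$ is $(R_t)_*(\chi\sigma)+(1-\chi)\sigma+\sigma'$, where $\sigma':=\chi\,(m_b\circ R_t^{-1}-m_b)$. The density $\sigma'$ is $\cO(L^{-3})$, so its potential is $\cO(\log L/L)$ on $B(0,4L)$. As the moves of distinct particles are independent,
\begin{align*}
\dE\mathcal D={}&-\frac12\,\dE\iint'\log\frac{|R_t(z-z')|}{|z-z'|}\,\chi(z)\chi(z')\,d\sigma\,d\sigma\\
&-\dE\iint'\log\frac{|R_tz-z'|}{|z-z'|}\,\chi(z)(1-\chi(z'))\,d\sigma\,d\sigma+\cO(L\log L).
\end{align*}
For $|t|\leq1$ we have $\log(|R_tz|/|z|)=t\Re(\alpha\bar z/z)+t^2k_t(z)$, with $k_t$ uniformly as in Lemma \ref{le:cut}. Thus
\[
0\leq-\frac t2\Re(\alpha\,\dE I)+Ct^2L^2\log^2L+CL^{4/3}\log^3L .
\]
Taking $t=\pm L^{-1/3}$ gives $|\Re(\alpha\,\dE I)|\leq CL^{5/3}\log^3L$.

\emph{Step 2: comparison of $I$ with $T$.} Let $B:=B(0,2L)$. For $z\in B$ we have $\int_B(x-z)^{-1}dx=-\pi\bar z$. Consequently, for $z,z'\in B(0,L)$,
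\[
\int_B\frac{dx}{(x-z)(x-z')}=-\pi\,\frac{\bar z-\bar z'}{z-z'},\qquad\int_B\big(\kappa(x-z)-(x-z)^{-2}\big)\,dx=0 .
\]
Therefore
\[
-\pi I=\int_B\Big[(2\chi\,\partial h+\mathcal E)^2-\sum_j\chi(z_j)^2\kappa(\cdot-z_j)\Big],\qquad\mathcal E(x):=\int\frac{\chi(z)-\chi(x)}{x-z}\,d\sigma(z).
\]
Split the integrand of $\mathcal E(x)$ with the cutoff $\varphi(z-x)$. The near part contributes $\cO((1+X(B(x,1)))/w)$. The Laplacian of the far part is $\cO(1/w)$ on $B(x,1)$. Elsewhere it is supported in the layer and is $\cO(w^{-2}|z-x|^{-1}+w^{-1}|z-x|^{-2})$. Its $L^1$ norm is thus $\cO(\log L/w)$, and \eqref{eq:test} gives $\|\mathcal E(x)\|_3\leq C\log^2L/w$.

Moreover $|\chi(z_j)^2-\chi(x)^2|\,|\kappa(x-z_j)|\leq C/(w|x-z_j|)$. With \eqref{eq:grad} and Lemma \ref{le:apriori}(i), we obtain
\[
\dE\Big|\pi I+\int\chi^2T\Big|\leq CL^{5/3}\log^2L .
\]
Together with Step 1, this proves \eqref{eq:shear}.
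\end{proof}

\section{Proof of Lemma \ref{le:incr}}\label{se:incr}

Place the origin at the dilation of a fixed point of $S$, at distance $\de\sqrt n/2$ from $\Gamma$. Let $L:=C_0|p|^{1/2}$, write $B_r:=B(0,r)$, and take $w$ and $\chi$ as in Section \ref{se:ward}, with $|\cdot|_*=|\cdot|$. Set
\[
m_0:=m(0),\quad m_1:=m_0+\frac p{\int\chi},\quad b:=(m_1-m_0)\chi,\quad\mathcal S:=\pi L^2(m_1\log m_1-m_0\log m_0).
\]
We choose $C_0$ so that $|b|\leq m/2$. Let $q:=N-\nu(\dC)$. Below, $o(1)$ refers to $n\to\infty$ at fixed $p$, while $o(L^2)$ refers to $|p|\to\infty$ with $n\geq n_0(p)$. Subtracting the two formulas of the next lemma gives $\Psi(N+p)-\Psi(N)\geq-o(L^2)$, which is Lemma \ref{le:incr}.

\begin{lemma}[Spreading and surgery]
Uniformly over admissible pairs,
\begin{align}
\log\frac{K_{N+p}(b)}{K_{N+p}}&=-\frac\be2\big((q+p)^2-q^2\big)\gamma+p\,\om(\Theta)-\Big(1-\frac\be4\Big)\mathcal S+o(L^2),\label{eq:spread}\\
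\log\frac{K_{N+p}(b)}{K_N}&\geq-pf_\be-\Big(1-\frac\be4\Big)\mathcal S-o(L^2).\label{eq:surgery}
\end{align}
\end{lemma}

\begin{proof}[Proof of \eqref{eq:spread}]
For $0\leq t\leq1$ consider the gas of $N+p$ particles perturbed by $tb$. Its net charge is $q_t:=q+(1-t)p$, and $\frac d{dt}\log K_{N+p}(tb)=-\be\,\dE\int hb$.

We need a field $J$ on $D$, supported in $\cC_1$, with $\dv J=b$ and $J=p\nabla G/2\pi$ on $\Gamma$. Since $\nabla U^b=pz/|z|^2$ outside $B_L$, we can take
\[
J(z)=\frac1{2\pi}\,\varphi\Big(\frac{4z}{\de\sqrt n}\Big)\nabla U^b(z)+\frac p{\sqrt n}\,J_1\Big(\frac z{\sqrt n}\Big),
\]
where $J_1$ is smooth and independent of $n$ and $p$. To construct $J_1$, extend its boundary values smoothly, keeping the divergence zero near $\Gamma$. The divergence still to be produced then has integral zero and compact support in the connected inner collar. It is therefore the divergence of a smooth field compactly supported there.

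Set $\psi:=J/m_{tb}$ on $D$, and $\psi:=\varphi(4s/(\de\sqrt n))\,(pG/\partial_s\zeta)\nabla s$ on $\Omega$. As in Section \ref{se:moments}, $\psi$ is Lipschitz and $\dE X(\psi\cdot\nabla\zeta)=p\,\dE X(G)+o(1)$. Since $U^\om=\gamma+G$, integration by parts gives
\begin{align*}
\int_DJ\cdot\nabla h&=p\big(q_t\gamma+X(G)+\om(u)\big)-\int hb,\\
\int_Dm_{tb}\dv\psi&=\int b\,(1+\log m_{tb})-p\,\om(\log m).
\end{align*}
By Lemma \ref{le:ward}(i),
\[
\frac d{dt}\log K_{N+p}(tb)=-\be pq_t\gamma+p\,\om(\Theta)-\Big(1-\frac\be4\Big)\int b\,(1+\log m_{tb})+\be\,\mathrm{Err}(\psi)+o(1).
\]

We bound the error with Lemma \ref{le:ward}(ii). On $B_{2L}$, the quantity $|\nabla\psi|+w|\nabla^2\psi|$ is $\cO(L/w)$ in the layer and $\cO(1)$ elsewhere. A partition into discs of radius $w$ gives a contribution $\cO(L^2w^{-1/16})$. On $D\setminus B_{2L}$ we have $|\nabla^j\psi|\leq CL^2|z|^{-1-j}$ for $j\leq2$, and discs of radius $c|z|$ give $\cO(L^{2-1/16})$. The set $\Omega$ contributes $\cO(|p|/\sqrt n)$. So $\mathrm{Err}(\psi)=o(L^2)$, and integration in $t$ proves \eqref{eq:spread}.
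\end{proof}

\begin{proof}[Proof of \eqref{eq:surgery}]
We remove a set $Y\subset B_L$ of particles and replace it by a set $Y'\subset B_L$ with $|Y'|=|Y|+p$. Let $Z$ be the set of remaining particles. The excess charge
\[
\xi:=N-|Z|-m_0\int\chi=(Y-m_0\chi)(\dC)=(Y'-m_1\chi)(\dC)
\]
depends only on $Z$. With $v_Z:=U^{Z-\nu+m_0\chi}+u$, there is a function $H^{\mathrm{out}}$ such that
\begin{equation}\label{eq:split}
\begin{aligned}
H_0(Y+Z)&=H^{\mathrm{out}}(Z)+F(Y-m_0\chi)-(Y-m_0\chi)(v_Z),\\
H_b(Y'+Z)&=H^{\mathrm{out}}(Z)+F(Y'-m_1\chi)-(Y'-m_1\chi)(v_Z).
\end{aligned}
\end{equation}
Integrals over $j$-point configurations are taken with Lebesgue measure divided by $j!$.

Choose $C_1$ so that, in the unperturbed gas with $N$ particles, the layer contains at most $C_1Lw/2$ particles with probability at least $3/4$. Next choose radii $r_1<L-w$ and $r_0>L$, both $L+\cO(w)$, such that $M_i:=\pi m_ir_i^2$ are integers and the positive measures
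\[
\nu_0:=m_0(\IND_{B_{r_0}}-\chi),\qquad\nu_1:=m_1(\chi-\IND_{B_{r_1}})
\]
have mass at least $2C_1Lw$. Let $\hat\nu_i:=\nu_i/\nu_i(\dC)$. The potential $U^{\hat\nu_i}$ is constant on $B_{r_1}$, and lies between $\log r_1$ and $\log r_0$ on $B_{r_0}$. Hence, if $Y$ has $\cO(Lw)$ points outside $B_{r_1}$,
\begin{equation}\label{eq:ring}
\big|\xi\,(Y-m_0\chi)(U^{\hat\nu_i})\big|\leq C|\xi|\big(|\xi|\log L+w^2\big)\leq C\mathcal W,\qquad\mathcal W:=(\xi^2+L^{4/3})\log L .
\end{equation}
If $V$ consists of $j=\nu_i(\dC)\pm\xi=\cO(Lw)$ independent points of law $\hat\nu_i$, then
\begin{equation}\label{eq:fill}
\dE F(V-\nu_i)=(\xi^2-j)\,F(\hat\nu_i)=\cO(\mathcal W).
\end{equation}
Since $\hat\nu_i$ has density at most $1$, the measure $dV$ dominates $1/j!\geq e^{-C\mathcal W}$ times the law of $V$.

\emph{Step 1: choice of $Y$.} Apply Markov's inequality with Lemma \ref{le:apriori}, \eqref{eq:test} and Lemma \ref{le:cut}. With probability at least $1/2$, the above bound on the layer holds, together with
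\begin{gather*}
X(B_L\setminus B_{r_1})\leq CLw,\quad|\sigma|(\dC)\leq CL^2,\quad|\sigma(\chi)|\leq CL^{2/3}\log L,\quad|\hat\nu_1(\tilde h)|\leq C\log L,\\
\Big|\iint'\log|z-z'|\,\chi(z)(1-\chi(z'))\,d\sigma\,d\sigma\Big|\leq CL^{4/3}\log^3L .
\end{gather*}
Fix such an $X$, and put each $z_j$ in $Y$ independently with probability $\chi(z_j)$. Then $|\xi|\leq C_1Lw$ for every outcome, and $\xi^2$ has mean $\cO(L^{4/3}\log^2L)$. On $B_{2L}$ we have $v_Z=\bar h(0)+U^{\sigma-Y+m_0\chi}$. As $Y-m_0\chi-\xi\hat\nu_1$ has mass zero,
\[
(Y-m_0\chi-\xi\hat\nu_1)(v_Z)=(Y-m_0\chi)(U^{\sigma-Y+m_0\chi})-\xi\,\hat\nu_1(\tilde h)+\xi\,(Y-m_0\chi)(U^{\hat\nu_1}).
\]
Since $m=m_0+o(1)$ on $B_L$, the mean of the first term on the right is the double integral above, up to $o(1)$. The other two terms are $\cO(\mathcal W)$. So for large $L$ some outcome satisfies
\[
(Y-m_0\chi-\xi\hat\nu_1)(v_Z)+\xi^2\log^2L\leq L^{3/2}.
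\]
Let $\mathcal H(Z):=H^{\mathrm{out}}(Z)-\xi\,\hat\nu_1(v_Z)$. Let $\mathcal Z$ be the set of configurations in $O$ with $|\xi|\leq C_1Lw$, no point in $B_{L-w}$, and at most $C_1Lw$ points in $B_L$. Summing over the possible splittings of $X$ and using \eqref{eq:split}, we get
\begin{equation}\label{eq:upper}
\frac{K_N}2\leq e^{\be L^{3/2}}\int_{\mathcal Z}e^{-\be\mathcal H(Z)-\be\xi^2\log^2L}\int e^{-\be F(Y-m_0\chi)}\,dY\,dZ .
\end{equation}
Here $Y\subset B_L$ has $N-|Z|$ points, at most $CLw$ of them outside $B_{r_1}$.

\emph{Step 2: the part removed.} Complete $Y$ by a set $V$ of $j=\nu_0(\dC)-\xi$ independent points of law $\hat\nu_0$. This gives $M_0$ points in $B_{r_0}$, and each such configuration comes from at most $M_0^j\leq e^{C\mathcal W}$ pairs $(Y,V)$. By \eqref{eq:ring} and \eqref{eq:fill}, the mean over $V$ of $F(Y+V-m_0\IND_{B_{r_0}})$ is $F(Y-m_0\chi)+\cO(\mathcal W)$. Jensen's inequality gives
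\begin{equation}\label{eq:removed}
\int e^{-\be F(Y-m_0\chi)}\,dY\leq e^{C\mathcal W}\,\cK(M_0,m_0).
\end{equation}

\emph{Step 3: the part inserted.} Given $Z\in\mathcal Z$, take $Y':=Y''+V$. Here $Y''$ follows the Gibbs law on $B_{r_1}^{M_1}$ with partition function $\cK(M_1,m_1)$, and $V$ is an independent sample of $\nu_1(\dC)+\xi$ points from $\hat\nu_1$. Each configuration $Y'+Z$ comes from at most $2^{CLw}$ triples $(Y'',V,Z)$.

The mean of $Y''-m_1\IND_{B_{r_1}}$ is radial with mass zero. By Newton's theorem it does not interact with $V-\nu_1$. Its integral against $v_Z$ is $o(1)$, since $\Delta v_Z=2\pi(m_0-m)$ on $B_{r_1}$. By \eqref{eq:split} and \eqref{eq:fill}, the mean of $H_b(Y'+Z)-F(Y''-m_1\IND_{B_{r_1}})$ is thus $\mathcal H(Z)+\cO(\mathcal W)$. Jensen's inequality gives
\begin{equation}\label{eq:lower}
K_{N+p}(b)\geq\cK(M_1,m_1)\int_{\mathcal Z}e^{-\be\mathcal H(Z)-C\mathcal W}\,dZ .
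\end{equation}

For large $L$, the term $\be\xi^2\log^2L$ in \eqref{eq:upper} absorbs the terms $C\xi^2\log L$ coming from \eqref{eq:removed} and \eqref{eq:lower}. Therefore
\[
\log\frac{K_{N+p}(b)}{K_N}\geq\log\frac{\cK(M_1,m_1)}{\cK(M_0,m_0)}-CL^{3/2}.
\]
Finally $M_i=\pi m_iL^2+\cO(Lw)$ and $M_1-M_0=p+\cO(Lw)$, so \eqref{eq:free} gives \eqref{eq:surgery}.
\end{proof}

\end{document}
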